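\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{oldthm}{Theorem}
\renewcommand{\theoldthm}{\Alph{oldthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\VV}{\mathcal V}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\allowdisplaybreaks

\begin{document}

\title{Rough multilinear singular integrals along nilpotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B20; Secondary 37A30, 43A80, 60L20}

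\begin{abstract}
We consider $m$-linear singular integrals with a rough kernel $\Omega(y/|y|)|y|^{-mn}$, in which each function is moved by its own measure preserving action of $\R^n$. Suppose that these actions generate a nilpotent group. We prove that the operator, and the $r$-variation of its truncations for $r>2$, maps $L^{p_1}\times\dots\times L^{p_m}$ to $L^p$ under the conditions known to be optimal for translations: $\Omega\in L\log L$ if $p\ge1$, or $\Omega\in L^q$ and
\[
\sum_{i\in J}\frac1{p_i}+\frac{|J|-1}{q}<|J|\qquad\text{for all nonempty }J\subset\{1,\dots,m\}.
\]
Here $1<p_i<\infty$ and $1/p=\sum1/p_i$. For general actions the estimate fails, even when $\Omega$ is smooth.
\end{abstract}

\maketitle

\section{Introduction}

Calder\'on and Zygmund \cite{CZ} proved that convolution with $\Omega(y/|y|)|y|^{-n}$ is bounded on $L^p$, $1<p<\infty$, when $\Omega\in L\log L(\Sp^{n-1})$ has mean zero. By transference \cite{Cal}, the translations in their theorem can be replaced by any measure preserving action of $\R^n$. We study the multilinear form of this statement, where there are several functions and hence room for several actions.

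By a \emph{flow} we mean a measurable, measure preserving action $(U^y)_{y\in\R^n}$ on a $\sigma$-finite measure space $\mathcal X$. Let $m\ge2$, let $\Omega\in L^1(\Sp^{mn-1})$ have mean zero, and put $K(y)=\Omega(y/|y|)|y|^{-mn}$. For flows $U_1,\dots,U_m$ on $\mathcal X$ and $f=(f_1,\dots,f_m)$, define
\[
\LL_\Omega^{a,b}f(x)=\int_{a<|y|<b}K(y)\prod_{i=1}^mf_i(U_i^{y_i}x)\,dy,\qquad
\LL_\Omega f=\lim_{a\to0,\ b\to\infty}\LL_\Omega^{a,b}f .
\]
Throughout, $1<p_i<\infty$ and $1/p=\sum_i1/p_i$.

Most of the literature concerns the translations $U_i^yx=x-y$ of $\R^n$. After the work of Coifman and Meyer \cite{CM}, bilinear operators with rough kernels were treated in \cite{GHH,GHS}. He and Park then obtained the following result.

\begin{oldthm}[\cite{HP}]
For translations and $m=2$, the operator $\LL_\Omega$ maps $L^{p_1}\times L^{p_2}$ to $L^p$ if $\Omega\in L^q$ with $q>\max(\frac43,\frac p{2p-1})$.
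\end{oldthm}

They asked for the best range of $q$. For translations this is now understood, through the work of Grafakos, He, Honz\'ik and Park, Dosidis and Slav\'ikov\'a, Park, and Cen.

\begin{oldthm}[\cite{GHHP,DS,Park,Cen}]\label{B}
For translations, $\LL_\Omega$ and its maximal truncation map $L^{p_1}\times\dots\times L^{p_m}$ to $L^p$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\Omega\in L\log L$ and $p\ge1$;
\item[(ii)] $\Omega\in L^q$, $1<q\le\infty$, and
\begin{equation}\label{range}
\sum_{i\in J}\frac1{p_i}+\frac{|J|-1}q<|J|\quad\text{for all nonempty }J\subset\{1,\dots,m\}.
\end{equation}
\end{enumerate}
\end{oldthm}

The open region \eqref{range} cannot be enlarged \cite{GHHP,DS}. In (i), neither the Orlicz space nor the range of $p$ can be enlarged \cite{Cen}.

Much less is known when the flows differ. If $n=1$ and $U_i$ translates the $i$th coordinate of $\R^m$, then $\LL_\Omega$ is a \emph{twisted paraproduct}. For odd $\Omega$ it is an average of simplex Hilbert transforms. For $m=2$ and smooth kernels, Kova\v c \cite{Kov} proved boundedness when $p<2$. Durcik and Roos \cite{DR} treated one bounded kernel for $m=2,3$ and obtained a conditional result for larger $m$. The closest predecessor of our work is due to Lin and Slav\'ikov\'a.

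\begin{oldthm}[\cite{LS}]\label{C}
For the two coordinate translations of $\R^2$, the operator $\LL_\Omega$ maps $L^{p_1}\times L^{p_2}$ to $L^p$ if $\Omega\in L^q(\Sp^1)$, $q>1$, $p<2$ and $1/p+1/q<2$.
\end{oldthm}

The range $p\ge2$ is listed there as open even for smooth kernels. The recent bounds for the triangular Hilbert transform \cite{OA} concern the same two flows, with $p_1=p_2=3$. All these results use that the flows commute. We know of no earlier estimate for noncommuting flows.

We say that $U_1,\dots,U_m$ \emph{generate a nilpotent group of step at most $d$} if they come from continuous homomorphisms of $\R^n$ into a connected nilpotent Lie group of step at most $d$ that acts measurably on $\mathcal X$ and preserves the measure. Put
\[
\VV^r_\Omega f=\sup_{0<t_0<\dots<t_J}\Big(\sum_{j}|\LL_\Omega^{t_{j-1},t_j}f|^r\Big)^{1/r}.
\]

\begin{theorem}\label{main}
Suppose that $U_1,\dots,U_m$ generate a nilpotent group of step at most $d$, and let $r>2$. In each of the cases \textup{(i)} and \textup{(ii)} of Theorem \ref{B},
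\[
\|\VV^r_\Omega f\|_{L^p(\mathcal X)}\le C\|\Omega\|\prod_{i=1}^m\|f_i\|_{L^{p_i}(\mathcal X)},
\]
where $\|\Omega\|$ is the $L\log L$ norm or the $L^q$ norm, respectively. The constant depends only on $m,n,d$ and the exponents. In particular, the limit $\LL_\Omega f$ exists almost everywhere and in $L^p$, and satisfies the same bound.
\end{theorem}

The conditions are optimal, since they are optimal for translations. For translations some of the results above also allow $p_i=\infty$; we do not treat infinite exponents.

With $d=1$ the theorem removes the restrictions $m=2$, $n=1$ and $p<2$ from Theorem \ref{C}. It also bounds $\int K(y)\prod f_i(x-A_iy_i)\,dy$ uniformly in the linear maps $A_i$. The simplest noncommutative example is
\[
\mathrm{p.v.}\int_{\R^2}K(y)\,f_1(x_1+y_1,x_2,x_3)\,f_2(x_1,x_2+y_2,x_3+x_1y_2)\,dy .
\]
Nilpotency is the hypothesis of Walsh's theorem on multiple ergodic averages \cite{Wal}. As in that theorem, it cannot simply be dropped.

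\begin{proposition}\label{counter}
Let $m=2$, $n=1$ and $\Omega(\theta)=\theta_1$. For all $1<p_1,p_2<\infty$, the norm of $\LL_\Omega:L^{p_1}\times L^{p_2}\to L^p$ can be made arbitrarily large by a choice of two flows on a probability space.
\end{proposition}

The proof of Theorem \ref{main} has three parts. First, the rough kernel is removed, leaving a sum $\sum_kX^2_{k-1}\cdots X^m_{k-1}(X^1_k-X^1_{k-1})$ of martingales in $m$ different filtrations. Second, the sewing argument of rough path theory \cite{Lyons,FH} reduces this sum to the L\'evy area of two of the martingales. For a single filtration, such areas were estimated in \cite{DMT,KZ}. Third, we estimate the area for two filtrations that do not commute. This is the main step, and the Cauchy--Schwarz and telescoping method of \cite{Kov} is not available for it. We apply instead a weak regularity lemma \cite{FK,TTV} to the dualizing function, on all scales at once. At accuracy $\ep$ it produces a structured function described by $\ep^{-A}$ bits. An entropy argument shows that these bits cost only an arbitrarily small power of $\ep^{-1}$, while Young's inequality gains a factor $\ep$.

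Section 2 collects the tools. Sections 3 and 4 contain the first part, Section 5 the second and Section 6 the third. Proposition \ref{counter} is proved in Section 7, and a geometric lemma in the appendix.

\medskip
\emph{Notation.} Implicit constants, and small constants $c>0$, may depend on $m,n,d$ and the exponents, but never on the number of scales. For a sequence $z$ we write $dz_k=z_k-z_{k-1}$ and $z_{t,t'}=z_{t'}-z_t$. For any function $A_{t,t'}$ of two times, $V^r(A)$ is the supremum of $(\sum_j|A_{t_{j-1},t_j}|^r)^{1/r}$ over increasing sequences of times. This defines $V^r(z)$, and we put $\|z\|_{V^r}=\sup|z|+V^r(z)$.

\section{Preliminaries}

\subsection{Variation}
We use freely the martingale inequalities of Doob, Burkholder and Stein, and L\'epingle's inequality \cite{Lep}: a martingale $X$ generated by $f$ satisfies $\big\|\|X\|_{V^r}\big\|_s\lesssim\|f\|_s$ for $r>2$ and $1<s<\infty$.

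Young's inequality \cite{Young} states that, for a bounded bilinear form $B$ on normed spaces and $1/r+1/\rho>1$,
\begin{equation}\label{young}
\Big|\sum_kB(dx_k,z_k)\Big|\lesssim\|B\|\,V^r(x)\,\|z\|_{V^\rho}.
\end{equation}
If $z$ changes its value at most $J\ge1$ times and $\rho<r$, then H\"older's inequality gives
\begin{equation}\label{steps}
\|z\|_{V^\rho}\lesssim J^{1/\rho-1/r}\|z\|_{V^r}.
\end{equation}

\subsection{Interpolation}
We use the multilinear Riesz--Thorin theorem, which allows target exponents below $1$; see \cite{GM}. It applies to variations over a finite set of times. Indeed, such a variation is a seminorm, so it can be linearized by a measurable choice of a linear functional of norm at most one at each point.

\subsection{The model group}
Let $\mathfrak g$ be the Lie algebra generated by $m$ copies of $\R^n$, subject only to the relations that each copy is abelian and that brackets of length greater than $d$ vanish. It is stratified. Let $G$ be its simply connected group, with Haar measure, dilations and a left invariant Carnot--Carath\'eodory metric. Let $e_i:\R^n\to G$ be the $m$ generating homomorphisms. The \emph{model flows} are $U_i^yx=x\,e_i(-y)$.

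Let $\pi_i:G\to\R^n$ be the homomorphism with $\pi_ie_i=\mathrm{id}$ and $\pi_ie_j=0$ for $j\ne i$. In the coordinates $x=x'e_i(v)$, $x'\in\ker\pi_i$, Haar measure is $dx'\,dv$ and $U_i$ is translation in $v$. We write $*_i$, $\MM_i$ and $P^i_k$ for convolution, the Hardy--Littlewood maximal operator, and averaging over dyadic cubes of side $2^{-k}$, all in the variable $v$. We speak of $P^i_k$-measurable functions and $P_k^i$-atoms in the obvious sense.

Fix $0\le\phi\in C_c^\infty(\R^n)$ with integral $1$, such that $\Phi=\phi^{\otimes m}$ is supported in the unit ball. Put $\phi_k=2^{kn}\phi(2^k\cdot)$ and $\Phi_k=\phi_k^{\otimes m}$. By Jones, Seeger and Wright \cite{JSW},
\begin{equation}\label{jsw}
\Big\|\Big(\sum_k|\phi_k*_if-P^i_kf|^2\Big)^{1/2}\Big\|_s\lesssim\|f\|_s,\qquad1<s<\infty.
\end{equation}

When $m=2$ we write $P_k=P_k^1$ and $Q_k=P_k^2$, and we fix Christ cubes \cite{Chr2} in $G$. These are nested partitions $\DD_k$, $k\in\Z$. Each $I\in\DD_k$ has diameter $\lesssim2^{-k}$ and contains a ball of radius $\gtrsim2^{-k}$. Its points within distance $t2^{-k}$ of the complement have measure $\lesssim t^c|I|$. Cubes of different generations $k=k(I)$ are regarded as different. Let $E_k$ be averaging over the cubes of $\DD_k$. Let $I^*$ be a ball of radius $\sim2^{-k(I)}$ containing all atoms of $P_{k(I)}$ and $Q_{k(I)}$ that meet $I$.

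\begin{lemma}\label{geom}
There are $c>0$ and $1<p_*<2$ with the following properties.
\begin{enumerate}
\item[(i)] For $I\in\DD_k$,
\[
\int_IP_k|u|\,Q_k|v|\lesssim|I|^{1-2/p_*}\|u\|_{L^{p_*}(I^*)}\|v\|_{L^{p_*}(I^*)}.
\]
\item[(ii)] $\|(1-P_k)E_j\|_{2\to2}+\|(1-Q_k)E_j\|_{2\to2}\lesssim2^{-c(k-j)}$.
\item[(iii)] If $O$ is a union of cubes of $\DD_k$, then
\[
\|P_k\one_OQ_k(1-E_j)\|_{2\to2}\lesssim2^{-c(j-k)}.
\]
\end{enumerate}
\end{lemma}

The proof is in the appendix.

\subsection{Separated scales}
Let $L\ge1$. Call $\psi\in C^1(\R^n)$ \emph{adapted to $k$ with constant $b$} if it has mean zero, is supported where $|z|\lesssim2^{-k}$, and satisfies $\|\psi\|_1\le b$ and $\|\nabla\psi\|_1\le b2^{k+L}$. Then
\[
|\wh\psi(\xi)|\lesssim b\,\omega_k(\xi),\qquad\omega_k(\xi):=\min(1,2^{-k}|\xi|,2^{k+L}/|\xi|).
\]

\begin{lemma}\label{sep}
Let $k$ run through finitely many $L$-separated integers, and let $\psi_k$ be adapted to $k$ with constant $b$. For $1<s<\infty$, uniformly in $L$,
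\[
\Big\|\sum_k\psi_k*_if\Big\|_s+\Big\|\Big(\sum_k|\psi_k*_if|^2\Big)^{1/2}\Big\|_s\lesssim b\|f\|_s .
\]
If also $|\wh{\psi_k}|\le\gamma$, then for $s=2$ one may replace $b$ by $\sqrt{b\gamma}$.
\end{lemma}

\begin{proof}
By separation, $\sum_k\omega_k^{1/2}\lesssim1$. This gives the $L^2$ statements. H\"ormander's integral for $\sum_k\pm\psi_k$ at a shift $h$ is at most a constant times
\[
b\sum_{2^k|h|\lesssim1}\min(1,2^{k+L}|h|)\lesssim b .
\]
Calder\'on--Zygmund theory and Khintchine's inequality finish the proof.
\end{proof}

\section{Proof of Theorem \ref{main}: reduction}

\subsection{Transference}
It suffices to treat the model flows and bounded functions of bounded support. Indeed, the given flows come from an action of $G$ on $\mathcal X$ in which $e_i(y)$ acts as $U_i^y$. Let the $f_i\in L^{p_i}(\mathcal X)$ be bounded, and restrict the truncation radii to a compact set. For $x\in\mathcal X$, apply the model estimate to the functions $g\mapsto f_i(g^{-1}x)$, restricted to a ball $B_{R+C}\subset G$. The left side controls the integral of $\VV_\Omega^rf(g^{-1}x)^p$ over $B_R$. Integrate in $x$, use H\"older's inequality, divide by $|B_R|$ and let $R\to\infty$.

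To pass to unbounded $f_i$, apply the result to $|\Omega|$ minus its mean. Together with the trivial bound for constant $\Omega$ on an annulus, this shows that the truncated integrals converge absolutely almost everywhere. Dominated convergence and Fatou's lemma then apply. From now on we work on $G$.

\subsection{Mollified kernels}
For $\sigma\in L^1(\R^{mn})$ put
\[
T_k^\sigma f(x)=\int\sigma(y)\prod_if_i\big(xe_i(-2^{-k}y_i)\big)\,dy .
\]
For a finite sequence $\sigma=(\sigma_k)$, let $\NN(\sigma)$ be the norm of $f\mapsto V^r(\sum_{k\le t}T_k^{\sigma_k}f)$ from $\prod L^{p_i}$ to $L^p$. The variation is taken in $t$.

\begin{proposition}\label{moll}
Let the $\sigma_k$ have mean zero and satisfy $|\sigma_k|\le\bar\sigma$, where $\bar\sigma$ is supported in $\{|y|\le2\}$. Let $L\ge1$ be an integer.
\begin{enumerate}
\item[(a)] If $p\ge1$, then $\NN(\sigma*\Phi_L)\lesssim L\|\bar\sigma\|_1$.
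\item[(b)] For all exponents, $\NN(\sigma*\Phi_L)\lesssim L^{m+1}\|\bar\sigma\|_\infty$.
\item[(c)] If all $p_i=2$, $\bar\sigma\le1$ and $|\wh{\sigma_k}|\le\gamma\le1$, then $\NN(\sigma*\Phi_L)\lesssim L^{m+1}\gamma^c$.
\item[(d)] Let $(\sigma^t)$ be a family of mean zero kernels whose pointwise total variation in $t$ is at most $\bar\sigma$. Then $f\mapsto(\sum_kV^1(T_k^{\sigma^t*\Phi_L}f)^2)^{1/2}$ obeys the bounds in \textup{(a)} and \textup{(b)}.
\end{enumerate}
\end{proposition}

We assume this proposition and prove Theorem \ref{main}. Normalize $\|f_i\|_{p_i}=1$, and suppose first that $\|\Omega\|_\infty\le1$. Let
\[
\sigma_k(y)=h_k(|y|)K(y)\one_{1/2<|y|\le1},\qquad|h_k|\le1 .
\]
As in \cite{DRdF}, the Cauchy--Schwarz inequality in the radial variable gives
\[
|\wh{\sigma_k}(\xi)|^2\lesssim\iint|\xi\cdot(\theta-\theta')|^{-1/4}\,d\theta\,d\theta'\lesssim|\xi|^{-1/4}.
\]
Write $\sigma^{(l)}=\sigma*\Phi_l*\Phi_l$. Then
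\[
\sigma^{(l+1)}-\sigma^{(l)}=\nu*\Phi_{l+1}+\nu*\Phi_l,\qquad\nu=\sigma*(\Phi_{l+1}-\Phi_l),
\]
with $|\nu_k|\lesssim1$ and $|\wh{\nu_k}|\lesssim2^{-l/8}$. Interpolate (b) with (c) and sum over $l\ge L$. For all exponents we get
\begin{equation}\label{tail}
\NN(\sigma-\sigma^{(L)})\lesssim2^{-cL}.
\end{equation}

Now take $h_k=1$ on a finite range of $k$, and put $\sigma^t=K\one_{t<|y|\le1}$ for $1/2\le t\le1$. On the corresponding range of radii, splitting into long and short variations gives
\[
\VV^r_\Omega f\lesssim V^r\Big(\sum_{k\le t}T_k^{\sigma_k}f\Big)+\Big(\sum_kV^r(T_k^{\sigma^t}f)^r\Big)^{1/r}.
\]
The contributions of $\sigma^{(L)}$ and $(\sigma^t)^{(L)}$ are covered by (a), (b) and (d), with the majorant $|\sigma^{1/2}|*\Phi_L$. The remaining long variation is covered by \eqref{tail}.

For the remaining short variation, let $J\subset(1/2,1]$ be a dyadic interval of length $2^{-j}$. Put $\sigma_J=K\one_{|y|\in J}$ and let $a_{k,J}$ be $T_kf$ with the kernel $\sigma_J-\sigma_J^{(L)}$. Apply \eqref{tail} with random signs $h_k$ that are constant on each $J$. Khintchine's inequality gives, uniformly in $j$,
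\[
\Big\|\Big(\sum_{k}\sum_{|J|=2^{-j}}|a_{k,J}|^2\Big)^{1/2}\Big\|_p\lesssim2^{-cL}.
\]
For $1<s<\min p_i$, H\"older's inequality gives
\[
|a_{k,J}|\lesssim2^{-j/s'}\prod_i(\MM_i|f_i|^s)^{1/s}.
\]
Every interval is a union of dyadic intervals with at most two of each length. So the short variation is at most a constant times $\sum_j(\sum_{k,J}|a_{k,J}|^r)^{1/r}$. Since $r>2$, the last two displays bound its $L^p$ norm by $2^{-cL}$, with a smaller $c$. We have proved
\begin{align}
\|\VV_\Omega^rf\|_p&\lesssim\|\Omega\|_\infty&&\text{for all exponents},\label{bdd}\\
\|\VV_\Omega^rf\|_p&\lesssim L\|\Omega\|_1+2^{-cL}\|\Omega\|_\infty&&\text{for }p\ge1.\label{log}
\end{align}

An estimate of the form \eqref{log} is also the route to $L\log L$ in \cite{Cen}. Split $\Omega$ over the sets $\{|\Omega|\le1\}$ and $\{2^{j-1}<|\Omega|\le2^j\}$, $j\ge1$, and subtract the mean of each piece. Apply \eqref{log} to the $j$th piece with $L=\lceil2(j+1)/c\rceil$. The sum is $\lesssim1+\int|\Omega|\log(e+|\Omega|)$. This proves case (i).

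Case (ii) with $q=\infty$ is \eqref{bdd}. For $q<\infty$, condition \eqref{range} implies
\[
\sum_i\big(1/p_i-(1-\theta)\big)_+<\theta
\]
at $\theta=1/q$, and hence for some $1/q<\theta<1$. Take $b_i$ slightly larger than $\theta^{-1}(1/p_i-(1-\theta))_+$. Then $1/p_i=\theta b_i+(1-\theta)a_i$ with $0<a_i<1$, $b_i>0$ and $\sum b_i<1$. Regard the operator as multilinear in $(\Omega,f_1,\dots,f_m)$, after subtracting the mean of $\Omega$. Interpolate case (i), at the exponents $1/b_i$ and with $\Omega\in L^{\theta q}$, with \eqref{bdd} at the exponents $1/a_i$. This proves case (ii). \qed

\begin{remark}
The proof of \eqref{tail} used only that the $\sigma_k$ are uniformly bounded, have mean zero, live in the unit ball and have uniform Fourier decay. The kernel of a smooth Mikhlin symbol is a rapidly convergent series of dyadic sums of such pieces. So the $L^p$ bound also holds for these kernels, for all $1<p_i<\infty$.
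\end{remark}

\section{Proof of Proposition \ref{moll}}

We use the following estimate, which is proved in Sections 5 and 6. The roles of the $m$ indices in it can be permuted.

\begin{proposition}\label{mart}
Let $k_0<\dots<k_N$ be an arithmetic progression with difference $L$, and let $X^i_l=P^i_{k_l}u_i+\varepsilon^i_l$. Then
\[
\Big\|V^r\Big(\sum_{1\le l\le t}X^2_{l-1}\cdots X^m_{l-1}\,dX^1_l\Big)\Big\|_p\lesssim L_p\prod_i\Big(\|u_i\|_{p_i}+\big\|\|\varepsilon^i\|_{\ell^2}\big\|_{p_i}\Big),
\]
where $L_p=1$ if $p\ge1$ and $L_p=L$ if $p<1$.
\end{proposition}

We restrict $k$ to a residue class modulo $L$. Adding the classes costs a factor $L$ if $p\ge1$, and at most $L^m$ in general. For $|y|\le3$ put
\[
D^y_kf_i=\big(\phi_{k+L}(\cdot-2^{-k}y)-\phi_k\big)*_if_i,\qquad
S^yf_i=\Big(\sum_k|D_k^yf_i|^2\Big)^{1/2}.
\]
By Lemma \ref{sep}, $\|S^yf_i\|_{p_i}\lesssim\|f_i\|_{p_i}$. Since $\sigma_k$ has mean zero,
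\begin{gather*}
T_k^{\sigma_k*\Phi_L}f=\int\sigma_k(y)\prod_i\big(\phi_k*_if_i+D_k^{y_i}f_i\big)\,dy=\sum_{J\ne\emptyset}T_{k,J},\\
T_{k,J}=\prod_{j\notin J}\phi_k*_jf_j\int\sigma_k(y)\prod_{i\in J}D_k^{y_i}f_i\,dy .
\end{gather*}

\emph{Terms with $|J|\ge2$.} The sum $\sum_k|T_{k,J}|$ is at most a constant times
\begin{equation}\label{maj}
\prod_{j\notin J}\MM_jf_j\int\bar\sigma(y)\prod_{i\in J}S^{y_i}f_i\,dy .
\end{equation}
If $p\ge1$, Minkowski's inequality bounds the norm of \eqref{maj} by $\|\bar\sigma\|_1\prod\|f_i\|_{p_i}$. In general we replace $\bar\sigma$ by $\|\bar\sigma\|_\infty$; the integral then factors, and Minkowski's inequality applies to each factor. This handles (a) and (b). The expression in (d) is bounded by the sum of \eqref{maj} over all $J\neq\emptyset$, so (d) follows too.

For (c) we adapt the row and column splitting of \cite{GHH,GHS}. Let $\nu$ be the marginal of $\sigma_k$ in the variables $(y_i)_{i\in J}$. Then $\|\nu\|_2\lesssim1$ and $|\wh\nu|\le\gamma$. Put $\zeta=\gamma^{1/m}$ and
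\[
B_i=\{\xi_i:\|\wh\nu(\xi_i,\cdot)\|_2^2>\zeta\},\qquad\text{so that }|B_i|\lesssim1/\zeta .
\]
Partition frequency space into $\prod B_i$ and, for each $i$, the set where $i$ is the first index with $\xi_i\notin B_i$. This gives $\nu=\nu_0+\sum_{i\in J}\nu_i$ with
\[
\|\nu_0\|_2\lesssim\gamma^{1/2},\qquad\|\nu_i\|_2\lesssim1,\qquad\sup_{\xi_i}\|\wh{\nu_i}(\xi_i,\cdot)\|_2\le\zeta^{1/2}.
\]
Before splitting, insert in each variable a smooth cutoff $\chi(y_i)$ that equals $1$ for $|y_i|\le2$ and vanishes for $|y_i|\ge3$. Put
\[
F_{i,k}=\|\chi(y)D_k^yf_i\|_{L^2(dy)},\qquad
F'_{i,k}=\Big\|\int\nu_i(y_i,y')\chi(y_i)D_k^{y_i}f_i\,dy_i\Big\|_{L^2(dy')}.
\]
By the Cauchy--Schwarz inequality, the integral in $T_{k,J}$ is at most a constant times
\[
\gamma^{1/2}\prod_{i\in J}F_{i,k}+\sum_{i\in J}F'_{i,k}\prod_{j\in J\setminus\{i\}}F_{j,k}.
\]
We have $\sum_k\|F_{i,k}\|_2^2\lesssim\|f_i\|_2^2$. The function $F'_{i,k}$ is the norm of an $L^2(dy')$-valued Fourier multiplier applied to $f_i$ along the $i$th flow. Its symbol has norm $\lesssim\min(\zeta^{1/2},\omega_k)$. Hence $\sum_k\|F'_{i,k}\|_2^2\lesssim\zeta^{1/2}\|f_i\|_2^2$. Summing in $k$ and using H\"older's inequality gives (c) for these terms.

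\emph{Terms with $|J|=1$.} Let $J=\{1\}$ and $b=\|\bar\sigma\|_1$. Then
\[
T_{k,J}=(\psi_k*_1f_1)\prod_{j\ge2}\phi_k*_jf_j,\qquad\psi_k=\int\sigma_k(y)\phi_{k+L}(\cdot-2^{-k}y_1)\,dy .
\]
The kernel $\psi_k$ is adapted to $k$ with constant $O(b)$, and $\|\nabla^2\psi_k\|_1\lesssim b2^{2(k+L)}$. Put $u_1=\sum_k\psi_k*_1f_1$ and $X^1_k=\sum_{k'<k}\psi_{k'}*_1f_1$. Then
\[
X_k^1-\phi_k*_1u_1=\sum_{l\ge1}(\psi_{k-lL}-\phi_k*\psi_{k-lL})*_1f_1-\sum_{l\ge0}(\phi_k*\psi_{k+lL})*_1f_1 .
\]
The $l$th kernel in the first sum is adapted to $k-lL$ with constant $O(b2^{-(l-1)L})$. The $l$th kernel in the second is adapted to $k$ with constant $O(b2^{-lL})$. By Lemma \ref{sep} and \eqref{jsw},
\[
\|u_1\|_{p_1}+\Big\|\Big(\sum_k|X^1_k-P^1_ku_1|^2\Big)^{1/2}\Big\|_{p_1}\lesssim b\|f_1\|_{p_1}.
\]
In case (c), all these kernels have Fourier transform at most $2\gamma$ in modulus, so $b$ may be replaced by $\gamma^{1/2}$. Now apply Proposition \ref{mart} with $X^j_k=\phi_k*_jf_j$ for $j\ge2$, using \eqref{jsw} again. This completes the proof. \qed

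\section{Proof of Proposition \ref{mart}}

We may assume that $2<r<3$ and, by dilation, that $k_0=0$. For $m=2$, put $X_k=P_kf$ and $Y_k=Q_kg$, $0\le k\le N$, and define the area
\[
A_{t,t'}=A_{t,t'}(f,g)=\sum_{t<k\le t'}Y_{t,k-1}\,dX_k .
\]

\begin{proposition}\label{area}
For $\rho>1$, $1<p_1,p_2<\infty$ and $1/p=1/p_1+1/p_2$,
\[
\|V^\rho(A(f,g))\|_p\lesssim\|f\|_{p_1}\|g\|_{p_2}.
\]
\end{proposition}

\begin{proposition}\label{key}
Let $f,g$ be real, with $|f|,|g|\le1$ and $\|f\|_2^2,\|g\|_2^2\le\mm$. Let $|H|=\delta\mm$ with $0<\delta\le1/2$. For every $\eta>0$,
\[
\int_H\max_t\Big|\sum_{k=1}^tY_k\,dX_k\Big|\lesssim_\eta\delta^{-\eta}|H| .
\]
\end{proposition}

In this section we show that Proposition \ref{key} implies Proposition \ref{area}, and that the latter implies Proposition \ref{mart}.

\begin{proof}[Proof of Proposition \ref{mart}]
We first remove the errors $\varepsilon^i$, as in \cite{Kov}. With or without them, $\|X^i\|_{\ell^\infty}$ and $\|dX^i\|_{\ell^2}$ are controlled in $L^{p_i}$. For $j\ge2$, removing $\varepsilon^j$ changes the sum by an absolutely convergent series that contains the factor $|\varepsilon^j_{l-1}||dX^1_l|$. With $\Pi=\prod_{j\ge2}X^j$, the contribution of $\varepsilon^1$ is
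\[
\sum_{l\le t}\Pi_{l-1}\,d\varepsilon^1_l=\Pi_t\varepsilon_t^1-\Pi_0\varepsilon_0^1-\sum_{l\le t}\varepsilon^1_l\,d\Pi_l .
\]
Its $r$-variation is $\lesssim\|\varepsilon^1\|_{\ell^2}(\|\Pi\|_{\ell^\infty}+\|d\Pi\|_{\ell^2})$. So we may assume $\varepsilon^i=0$.

Put $A^j_{t,t'}=\sum_{t<l\le t'}X^j_{t,l-1}dX^1_l$. We claim that, pointwise,
\begin{equation}\label{sew}
V^r\Big(\sum_{l\le t}\Pi_{l-1}dX^1_l\Big)\lesssim\prod_i\|X^i\|_{V^r}+\sum_{j\ge2}V^{r/2}(A^j)\prod_{i\ne1,j}\|X^i\|_{V^r}.
\end{equation}
By homogeneity, assume that $\|X^j\|_{V^r}=1$ for $j\ge2$ and that the right side equals $1$. Let $\omega(t,t')$ be the sum of all $V^r(X^i)^r$ and $V^{r/2}(A^j)^{r/2}$, computed on $[t,t']$. It is superadditive and $O(1)$. With $\Pi^j=\prod_{i\ne1,j}X^i$, put
\[
\Xi_{t,t'}=\Pi_tX^1_{t,t'}+\sum_j\Pi^j_tA^j_{t,t'} .
\]
For $t\le u\le t'$ we have $A^j_{t,t'}=A^j_{t,u}+A^j_{u,t'}+X^j_{t,u}X^1_{u,t'}$. Therefore
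\[
\Xi_{t,u}+\Xi_{u,t'}-\Xi_{t,t'}=\Big(\Pi_{t,u}-\sum_j\Pi^j_tX^j_{t,u}\Big)X^1_{u,t'}+\sum_j\Pi^j_{t,u}A^j_{u,t'},
\]
which is $O(\omega(t,t')^{3/r})$. In a partition of $[t,t']$ with $J$ interior points, one of them has neighbours $u_\pm$ with $\omega(u_-,u_+)\le2\omega(t,t')/J$. Remove such points one at a time. Since $3/r>1$,
\[
\Big|\sum_{t<l\le t'}\Xi_{l-1,l}-\Xi_{t,t'}\Big|\lesssim\omega(t,t')^{3/r}.
\]
As $\Xi_{l-1,l}=\Pi_{l-1}dX^1_l$ and $|\Xi_{t,t'}|\lesssim\omega(t,t')^{1/r}$, this proves \eqref{sew}.

It remains to bound $V^{r/2}(A^j)$. The subgroup generated by $e_1$ and $e_j$ is a copy of the model group with $m=2$. Each of its left cosets has a representative in $\ker\pi_1\cap\ker\pi_j$. Working on each coset and integrating, we may thus assume $m=2$. In terms of the area $A$ over all integer times,
\[
A^j_{t,t'}=A_{k_t,k_{t'}}-\sum_{t<l\le t'}A_{k_{l-1},k_l}.
\]
The first term is controlled by Proposition \ref{area}. Also
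\[
\sum_l|A_{k_{l-1},k_l}|\le L\|dX\|_{\ell^2}\|dY\|_{\ell^2},
\]
which suffices for $p<1$. If $p\ge1$, then also $1/p_1+1/p_j\le1$. Take independent random signs $\ep_l$, and put $f^\ep=\sum\ep_lX_{k_{l-1},k_l}$ and $g^\ep=\sum\ep_lY_{k_{l-1},k_l}$. Then
\[
\sum_{t<l\le t'}A_{k_{l-1},k_l}=\mathbb E\,A_{k_t,k_{t'}}(f^\ep,g^\ep).
\]
Proposition \ref{area} and the inequalities of Minkowski and Burkholder give a bound independent of $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{area}]
We may take $f,g$ real. The area depends only on the increments $dX_k$ and $dY_k$, and is bilinear in them.

\emph{Step 1: bounded functions.} Suppose that $f=\sum dX_k$ and $g=\sum dY_k$ are bounded by $1$, and that their increments vanish outside sets $F$ and $F'$, respectively. Put $\mm=|F|+|F'|$ and $A^*=\max|A_{t,t'}|$. The area vanishes outside $F\cap F'$. Moreover,
\[
A^*\lesssim\max_t\Big|\sum_{k\le t}Y_kdX_k\Big|+1+\|dX\|_{\ell^2}\|dY\|_{\ell^2}.
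\]
So Proposition \ref{key} gives
\begin{equation}\label{Amax}
\int(A^*)^s\lesssim_s\mm\qquad\text{for all }1\le s<\infty.
\end{equation}
We claim that the same holds with $V^\rho(A)$ in place of $A^*$.

Let $D_k$ be the maximum of $|dX_k|$ on the $P_{k-1}$-atom, so that $D_k\le2^nP_{k-1}|dX_k|$. Define $D'_k$ similarly for $Y$. Put
\[
W_r=V^r(X)+V^r(Y)+\|D\|_{\ell^2}+\|D'\|_{\ell^2}.
\]
Then $\int W_r^s\lesssim\mm$ for $r>2$ and $1<s<\infty$. Let $o(t,t')$ be the largest of the oscillations of $X$ and $Y$ on $[t,t']$ and of the numbers $D_k,D_k'$, $t<k\le t'$. We have $o\le2$, and $\sum_jo(t_{j-1},t_j)^r\lesssim W_r^r$ for every partition.

For an integer $u\ge-1$, let $\kappa_0=0$. Let $\kappa_{a+1}$ be the first $k>\kappa_a$ at which $|X_k-X_{\kappa_a}|>2^{-u}$ or $D_k>2^{-u}$, and $\infty$ if there is none. The function
\[
f_{u,a}=\sum_k\one_{\kappa_a<k\le\kappa_{a+2}}\one_{D_k\le2^{-u}}\,dX_k
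\]
is a martingale transform of $f$, bounded by $4\cdot2^{-u}$. Define $g_{u,b}$ in the same way. For large $s$, define $Z$ by
\[
Z^s=\sum_{u\ge-1}\sum_{a,b\ge0}\frac{2^{-u}}{(1+a)^2(1+b)^2}\big(2^{2u}A^*(f_{u,a},g_{u,b})\big)^s .
\]
By \eqref{Amax}, $\int Z^s\lesssim\mm$.

Fix a point and times $t<t'$ with $2^{-u-1}<o:=o(t,t')\le2^{-u}$. The interval $(t,t']$ contains at most one $\kappa_a$. So, on this interval, $f$ has the same increments as some $f_{u,a}$, and counting jumps gives $1+a\lesssim(W_3/o)^3$. The same is true for $g$. Hence
\[
|A_{t,t'}|\lesssim Z\,W_3^{12/s}\,o(t,t')^{2-13/s}.
\]
For large $s$ we have $r:=\rho(2-13/s)>2$, and thus
\[
V^\rho(A)\lesssim ZW_3^{12/s}W_r^{2-13/s}.
\]
H\"older's inequality on $F\cap F'$ gives $\int V^\rho(A)^{s/2}\lesssim\mm$. The claim follows, since $s$ is arbitrarily large.

\emph{Step 2: general functions.} Let $\|f\|_{p_1}=\|g\|_{p_2}=1$. Put $f_k^*=\max_{0\le l\le k}P_l|f|$, $f^*=f^*_N$, and
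\[
f_a=\sum_k\one_{2^a<f^*_{k-1}\le2^{a+1}}\,dX_k,\qquad a\in\Z.
\]
Then $|f_a|\lesssim2^a$, and the increments of $f_a$ vanish outside $\{f^*>2^a\}$. Define $g^*$ and $g_b$ likewise. By Step 1, the functions $R_{ab}=2^{-a-b}V^\rho(A(f_a,g_b))$ satisfy
\[
\int R_{ab}^s\lesssim|\{f^*>2^a\}|+|\{g^*>2^b\}| .
\]
Let $w_{ab}=\min(2^{2ap_1-bp_2},2^{2bp_2-ap_1})$. Then $\sum_bw_{ab}\lesssim2^{ap_1}$ and $\sum_aw_{ab}\lesssim2^{bp_2}$. So $R=(\sum w_{ab}R_{ab}^s)^{1/s}$ satisfies $\|R\|_s\lesssim1$. For $s>2\max(p_1,p_2)$,
\begin{align*}
V^\rho(A)&\le R\sum_{2^a<f^*,\ 2^b<g^*}2^{a+b}w_{ab}^{-1/s}\\
&\lesssim R\Big((f^*)^{1-2p_1/s}(g^*)^{1+p_2/s}+(f^*)^{1+p_1/s}(g^*)^{1-2p_2/s}\Big).
\end{align*}
H\"older's and Doob's inequalities finish the proof.
\end{proof}

\section{Proof of Proposition \ref{key}}

In this section $m=2$, the letters $p,r,\rho,K,L$ are reassigned, and $d_ku=P_ku-P_{k-1}u$. Fix $0<\eta<1$. It suffices to prove the estimate with $3\eta$ in place of $\eta$.

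\subsection{Splitting by density}
The quantity to be estimated equals $\sum_k\int h\one_{k\le t(x)}Y_kdX_k$ for some measurable $t(x)$ and some $|h|\le\one_H$. At each $(x,k)$, let $\lambda_1$ be the least number $2^j\delta$, $j\ge0$, that is at least $\max_{1\le l\le k}P_l\one_H(x)$. Define $\lambda_2$ in the same way from $Q_l$. There are $O(\log^2(2/\delta))$ possible pairs $(\lambda_1,\lambda_2)$.

Fix one pair, and let $h_k$ be the restriction of $h\one_{k\le t(x)}$ to the set of $(x,k)$ where it occurs. For each $x$, the sequence $h_k(x)$ is constant on an interval and zero elsewhere. Also
\[
P_k|h_k|\le\lambda_1,\qquad Q_k|h_k|\le\lambda_2 .
\]
If $\lambda_1>\delta$ and $h_k(x)\ne0$, then the $P_{k-1}$-atom of $x$ lies in the set $\{\max_{0\le l\le N}P_l\one_H>2^{-n-1}\lambda_1\}$, whose measure is $\lesssim|H|/\lambda_1$. We may therefore restrict $f$ to this set, and argue similarly for $g$. In all cases we may assume
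\begin{equation}\label{small}
\lambda_1\|f\|_2^2+\lambda_2\|g\|_2^2\lesssim|H|.
\end{equation}
It remains to prove
\begin{equation}\label{goal}
|\Lambda|\lesssim\delta^{-2\eta}|H|,\qquad\Lambda:=\sum_{k=1}^N\int h_kY_k\,dX_k .
\end{equation}

\subsection{Uniformity and trees}
Define $p\in(p_*,2)$ by $1/p=(1-\eta)/2+\eta/p_*$. For $I\in\DD_k$ put
\[
\langle u\rangle_I=\Big(\frac1{|I|}\int_{I^*}|u|^p\Big)^{1/p},\qquad B_I^\varphi(u,v)=\frac1{|I|}\int_I\varphi\,P_ku\,Q_kv .
\]
Let $\|\varphi\|_I$ be the least constant in $|B_I^\varphi(u,v)|\le\|\varphi\|_I\langle u\rangle_I\langle v\rangle_I$. Note that $\|\varphi\|_I\le\|\psi\|_I$ if $|\varphi|\le\psi$ on $I$. Let $\|\varphi\|_{\Box,I}$ be the supremum of $|B_I^\varphi(\one_F,\one_{F'})|$ over $P_k$-measurable sets $F$ and $Q_k$-measurable sets $F'$.

By the Cauchy--Schwarz inequality,
\[
\int|h_k||P_ku||Q_kv|\le\sqrt{\lambda_1\lambda_2}\,\|u\|_2\|v\|_2 .
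\]
Interpolate Lemma \ref{geom}(i) with this bound, and also with the bound on $L^\infty\times L^\infty$. Since $\lambda_1,\lambda_2\ge\delta$, we obtain for $I\in\DD_k$ and $|\varphi|\le2$
\begin{equation}\label{norms}
\|h_k\|_I\lesssim\delta^{-\eta}\sqrt{\lambda_1\lambda_2},\qquad\|\varphi\|_I\lesssim\|\varphi\|_{\Box,I}^{1-p_*/p}\lesssim1 .
\end{equation}

Let $\mathcal S$ be a family of cubes of generations $1,\dots,N$ that contains the siblings of each of its members of generation at least $2$. We group the cubes of generations $1,\dots,N$ by their smallest ancestor in $\mathcal S\cup\DD_1$, a cube counting as its own ancestor. The groups are called \emph{trees}. A tree $\tau$ has a top cube $I_\tau$ of generation $k_\tau$, and its minimal cubes partition $I_\tau$.

Let $O_k=O_k^\tau$ be the union of the cubes in $\tau\cap\DD_k$. Let $\wt O_k$ be the union of the $P_{k-1}$-atoms that meet $O_k$, and put
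\[
f_\tau=\sum_{k\ge k_\tau}\one_{\wt O_k}\,dX_k .
\]
Define $g_\tau$ in the same way with $Q$ and $Y$. The sets $\wt O_k$ decrease for $k\geq k_\tau$, so $|f_\tau|,|g_\tau|\le2$. Both functions are supported in sets of measure $\lesssim|I_\tau|$. On $O_k$ we have
\[
d_kf_\tau=dX_k,\qquad Q_kg_\tau=Y_k-Y_{k_\tau-1}.
\]
Each atom meets only $O(1)$ cubes of the next generation. Hence
\begin{equation}\label{bessel}
\sum_\tau\|f_\tau\|_2^2\lesssim\|f\|_2^2,\qquad\sum_\tau\|g_\tau\|_2^2\lesssim\|g\|_2^2 .
\end{equation}

We say that $s$ has \emph{complexity $K$ on $\tau$} if $s=\sum_{b=1}^Ba_b\one_{\beta=b}$ with $B\le2^K$, where the $a_b$ are $P_{k_\tau}$-measurable with $|a_b|\le2$, and $\beta:G\to\{1,\dots,B\}$ is $Q_{k_\tau}$-measurable.

\begin{lemma}\label{reg}
There is $A=A(\eta)\ge1$ with the following property. For $0<\ep\le1/2$ there is a family $\mathcal S$ with $\sum_{I\in\mathcal S}|I|\le\ep^{-A}|H|$, whose trees carry functions $h_\tau,s_\tau$ bounded by $1$ such that:
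\begin{enumerate}
\item[(i)] $s_\tau$ has complexity $\ep^{-A}$ on $\tau$, and $s_\tau=0$ if $I_\tau\notin\mathcal S$;
\item[(ii)] every $I\in\tau$ satisfies $\|h_\tau-s_\tau\|_I\le\ep$ and $\|\one_{F_I}\|_I\le\ep$, where
\[
F_I=\{x\in I:h_k(x)\ne h_\tau(x)\text{ for some }k_\tau\le k\le k(I)\}.
\]
\end{enumerate}
\end{lemma}

Fix $\gamma>0$ with $24A\gamma\le\eta$, and define
\[
\frac1\rho=\frac12+\frac{2\gamma}3,\qquad\frac1r=\frac12-\frac\gamma3 .
\]
We take $\gamma$ so small that $p\le\rho<2<r<3$. Note that $1/\rho+1/r>1$ and $1/\rho-1/r=\gamma$.

\begin{lemma}\label{treeyoung}
Suppose that $\|\varphi\|_I\le\kappa$ for all $I\in\tau$. Let $Z_k$ be $Q_k$-measurable, and let $Z=Z'+Z''$ be any decomposition. Then
\[
\Big|\sum_k\int_{O_k}\varphi\,Z_k\,d_ku\Big|\lesssim\kappa\|u\|_2\,\big\|\|Z'\|_{V^\rho}+\|Z''\|_{\ell^2}\big\|_2 .
\]
\end{lemma}

\begin{lemma}\label{struct}
Suppose that $s$ has complexity $K\ge1$ on $\tau$, and that $\|s\|_I\le\kappa$ for all $I\in\tau$. For $0<\theta\le1/2$,
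\[
\Big|\sum_k\int_{O_k}s\,Q_kg_\tau\,d_kf_\tau\Big|\lesssim(\kappa+\theta)(K/\theta)^{3\gamma}\|f_\tau\|_2\|g_\tau\|_2+\theta K^{1/2}|I_\tau| .
\]
\end{lemma}

\subsection{Proof of the three lemmas}

\begin{proof}[Proof of Lemma \ref{reg}]
By \eqref{norms}, it suffices to obtain (ii) for $\|\cdot\|_{\Box,I}$ with a threshold $\ep_0$ that is a fixed power of $\ep$.

First we freeze $h_k$. Starting from a cube $J\in\DD_1$, stop at the maximal cubes $I$ below $J$ for which
\[
|\{x\in I:h_k(x)\ne h_{k(J)}(x)\text{ for some }k(J)\le k\le k(I)\}|>\ep_0|I| .
\]
Then repeat from each stopping cube. Each sequence $h_k(x)$ changes at most twice, and only for $x\in H$. So the stopping cubes have total measure at most $2|H|/\ep_0$. In the region that starts at $J$, put $h_\tau=h_{k(J)}$.

Within such a region, begin a \emph{run} at $J$ with $s=0$ and go down the generations. At a cube $I$, as long as $\|h_\tau-s\|_{\Box,I}>\ep_0$, choose sets $F,F'$ and a sign that witness this, and replace $s$ on $I$ by
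\[
\max\big(-1,\min(1,s\pm\ep_0\one_F\one_{F'})\big).
\]
This update lowers $\int_I|h_\tau-s|^2$ by at least $\ep_0^2|I|$. The final $s$ is passed to the children of $I$. Let $K=\lceil2\ep_0^{-2}\rceil$. As soon as the run has made $K$ updates at $I$ and its ancestors, abandon it on $I$ and begin a new run at $I$ with $s=0$. A new run makes at most $\ep_0^{-2}<K$ updates at its first cube, so the process is well defined.

For a run begun at $J'$, the update cubes, counted with multiplicity, have total measure at most $\ep_0^{-2}|H\cap J'|$. So the cubes where that run is abandoned have total measure at most $\frac12|H\cap J'|$. Summing a geometric series, the update cubes in the region of $J$ have total measure at most $2\ep_0^{-2}|H\cap J|$. Over all regions the total is $\lesssim\ep_0^{-3}|H|$.

Let $\mathcal S$ consist of the stopping cubes, the update cubes, and their siblings. On each tree, $s$ does not change and is a function of at most $K$ pairs $(\one_F,\one_{F'})$. This gives (i) and (ii).
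\end{proof}

\begin{proof}[Proof of Lemma \ref{treeyoung}]
The sum equals
\[
\sum_{I\text{ minimal in }\tau}|I|\sum_{k_\tau\le k\le k(I)}B_I^\varphi(d_ku,Z_k).
\]
Apply \eqref{young} in $L^p(I^*)$ to $Z'$, and the Cauchy--Schwarz inequality to $Z''$. Since $p\le\rho<2<r$, Minkowski's inequality bounds the $L^p$-valued norms of these sequences by the $L^p$ norms of the pointwise ones. So the inner sum is at most a constant times
\[
\kappa\,\big\langle V^r(P_\bullet u)+\|d_\bullet u\|_{\ell^2}\big\rangle_I\,\big\langle\|Z'\|_{V^\rho}+\|Z''\|_{\ell^2}\big\rangle_I .
\]
We have $\langle v\rangle_I\lesssim\inf_IM_pv$, where $M_pv=(M|v|^p)^{1/p}$ and $M$ is the Hardy--Littlewood maximal operator of $G$. Since $p<2$, $M_p$ is bounded on $L^2$. Sum over $I$ and use L\'epingle's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{struct}]
Write $s=\sum_ba_b\one_{\beta=b}$ and $u=f_\tau$. All sums over $k$ have $k\ge k_\tau$. We expand $g_\tau$ in the filtration generated by the cubes and by $\beta$. To keep rare values of $\beta$ under control, we add a small mass to each value. Put
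\[
\vartheta=\theta^2/B,\qquad w_b=\one_{\beta=b}+\vartheta,\qquad\text{so that }\sum_bw_b\le2 .
\]
Let $\wt G=G\times\{1,\dots,B\}$ carry the measure $w_b(x)\,dx$ on its $b$th copy. The operators $P_k$ and $Q_k$ act in $x$. For a sequence $W=(W_k)$ of functions on $\wt G$, define
\[
\wt\Lambda(u,W)=\sum_k\sum_b\int_{O_k}a_bw_b\,Q_kW_k(\cdot,b)\,d_ku .
\]
The sum in the lemma is $\wt\Lambda(u,\wt g)$, where $\wt g(x,b)=g_\tau(x)\one_{\beta(x)=b}/(1+\vartheta)$. Note that $|\wt g|\le2$ and $\|\wt g\|_{L^2(\wt G)}\le\|g_\tau\|_2$.

If $Q_kW_k=Z'_k+Z''_k$ on $\wt G$, then for any function $u'$,
\begin{equation}\label{ext}
|\wt\Lambda(u',W)|\lesssim(\kappa+\theta)\|u'\|_2\big\|\|Z'\|_{V^\rho}+\|Z''\|_{\ell^2}\big\|_{L^2(\wt G)}.
\end{equation}
Indeed, for the part $\one_{\beta=b}$ of $w_b$, apply Lemma \ref{treeyoung} with $\varphi=s$ and $Z_k=(Q_kW_k)(x,\beta(x))$. For the part $\vartheta$, apply it to each $\varphi=a_b$, with $\|a_b\|_I\lesssim1$. Then use $\vartheta\sum_b\|v(\cdot,b)\|_2\le\theta\|v\|_{L^2(\wt G)}$.

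Choose an integer $1\le L\lesssim K/\theta$ with $2^{-cL}\le\theta^3B^{-1/2}$, where $c$ is as in Lemma \ref{geom}. Define
\[
\Gamma_i(\cdot,b)=\frac{E_{iL}(w_b\wt g(\cdot,b))}{E_{iL}w_b}\quad(i\ge-1),\qquad\Gamma_{-2}=0 .
\]
For $i\ge-1$ this is a martingale on $\wt G$. It is bounded by $2$ and converges to $\wt g$ in $L^2$. Put $\Gamma^\sharp_{-2}=0$. Recursively, let $\Gamma^\sharp_i=\Gamma^\sharp_{i-1}$ where $|\Gamma_i-\Gamma^\sharp_{i-1}|\le\theta$, and $\Gamma_i^\sharp=\Gamma_i$ elsewhere. Put $\Gamma^\flat=\Gamma-\Gamma^\sharp$, so that $|\Gamma^\flat|\le\theta$. For $iL\le k<(i+1)L$, split
\[
\wt g=(\wt g-\Gamma_{i+2})+(\Gamma_{i+2}-\Gamma_{i-1})+\Gamma^\sharp_{i-1}+\Gamma^\flat_{i-1}.
\]
Below, $i$ always denotes the block that contains $k$.

\emph{First term.} For $j\ge i+2$, the function $w_b\,d\Gamma_{j+1}(\cdot,b)$ is annihilated by $E_{jL}$, and $jL-k>L$. Also $a_bd_ku$ is $P_k$-measurable, and $w_b$ commutes with $Q_k$. By Lemma \ref{geom}(iii) and Schur's test, the contribution is at most a constant times
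\[
\sum_b\sum_k\sum_{j\ge i+2}2^{-c(jL-k)}\|d_ku\|_2\|w_b\,d\Gamma_{j+1}(\cdot,b)\|_2\lesssim2^{-cL}B^{1/2}\|u\|_2\|g_\tau\|_2 .
\]
This is at most $\theta\|u\|_2\|g_\tau\|_2$.

\emph{Second term.} For each block $i$, apply \eqref{ext} with $u'$ equal to the sum of the $d_ku$ over that block. Take $Z'_k=Q_k(\Gamma_{i+2}-\Gamma_{i-1})$ in the block, $Z'_k=0$ outside it, and $Z''=0$. By \eqref{steps} and L\'epingle's inequality,
\[
\big\|\|Z'\|_{V^\rho}\big\|_{L^2(\wt G)}\lesssim L^\gamma\|\Gamma_{i+2}-\Gamma_{i-1}\|_{L^2(\wt G)}.
\]
Summing over $i$ by orthogonality gives $(\kappa+\theta)L^\gamma\|u\|_2\|g_\tau\|_2$.

\emph{Third term.} The sequence $\Gamma^\sharp$ changes at most $(V^r(\Gamma)/\theta)^r$ times. By \eqref{steps}, $\|\Gamma^\sharp\|_{V^\rho}\lesssim\theta^{-r\gamma}V^r(\Gamma)^{1+r\gamma}$. As $\wt g$ is bounded, L\'epingle's inequality gives
\begin{equation}\label{sharp}
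\big\|\|\Gamma^\sharp\|_{V^\rho}\big\|_{L^2(\wt G)}\lesssim\theta^{-3\gamma}\|g_\tau\|_2 .
\end{equation}
In particular, let $\Gamma^\circ$ be either $\Gamma^\sharp$ or $\Gamma^\flat$. Then $\sum_j\|d\Gamma^\circ_j\|_{L^2(\wt G)}^2\lesssim\theta^{-2}\|g_\tau\|_2^2$, and $d\Gamma^\circ_j(\cdot,b)$ is constant on the cubes of $\DD_{jL}$. We have $k-jL\ge L$ for $j\le i-1$, and $\vartheta\le w_b\le2$. So Lemma \ref{geom}(ii) and Schur's test give, for $R_k=Q_k$ or $R_k=P_{k-1}$,
\begin{equation}\label{err}
\Big(\sum_k\|(1-R_k)\Gamma^\circ_{i-1}\|_{L^2(\wt G)}^2\Big)^{1/2}\lesssim2^{-cL}\vartheta^{-1/2}\theta^{-1}\|g_\tau\|_2\le\theta\|g_\tau\|_2 .
\end{equation}
Apply \eqref{ext} with $Z'_k=\Gamma^\sharp_{i-1}$ and $Z''_k=(Q_k-1)\Gamma^\sharp_{i-1}$. By \eqref{sharp} and \eqref{err}, the contribution is $\lesssim(\kappa+\theta)\theta^{-3\gamma}\|u\|_2\|g_\tau\|_2$.

\emph{Fourth term.} By \eqref{err}, we may replace $Q_k\Gamma^\flat_{i-1}$ by $P_{k-1}\Gamma^\flat_{i-1}$ at a cost $\theta\|u\|_2\|g_\tau\|_2$. Recall that $\|u\|_2\lesssim|I_\tau|^{1/2}$. The term $k=k_\tau$ is then $O(\theta|I_\tau|)$.

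In the other terms we replace $\one_{O_k}$ by $P_{k-1}\one_{O_k}$. The differences $\one_{O_j}-\one_{O_{j-1}}$ are constant on the cubes of $\DD_j$, and their squared $L^2$ norms add up to at most $2|I_\tau|$. So Lemma \ref{geom}(ii) gives $\sum_k\|(1-P_{k-1})\one_{O_k}\|_2^2\lesssim|I_\tau|$, and this replacement also costs $O(\theta|I_\tau|)$.

What remains is $\sum_{k>k_\tau}\sum_b\int\varphi_{k,b}\,w_b\,d_ku$, where $\varphi_{k,b}$ is $P_{k-1}$-measurable and $|\varphi_{k,b}|\le2\theta$. Here $w_b$ may be replaced by $d_kw_b=\mu_k(b)-\mu_{k-1}(b)$, where $\mu_k(b)=P_k\one_{\beta=b}$. The probability vectors $\mu_k$ form a martingale. Let $\mathrm{Ent}$ denote Shannon entropy. By Pinsker's inequality,
\[
P_{k-1}\Big[\Big(\sum_b|\mu_k(b)-\mu_{k-1}(b)|\Big)^2\Big]\le2\big(\mathrm{Ent}(\mu_{k-1})-P_{k-1}\mathrm{Ent}(\mu_k)\big).
\]
Integrate over $\wt O_{k_\tau}$, which supports all $d_ku$, and sum over $k>k_\tau$. The right side telescopes to $O(K|I_\tau|)$. By the Cauchy--Schwarz inequality, the remaining sum is $\lesssim\theta K^{1/2}|I_\tau|$.
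\end{proof}

\subsection{Proof of \eqref{goal}}
For $l\ge1$, apply Lemma \ref{reg} with $\ep_l=2^{-l}\delta^2$, obtaining a family $\mathcal S_l$. Let $\mathcal T_l$ be the set of trees defined by $\mathcal S_1\cup\dots\cup\mathcal S_l$. This union has total measure $\lesssim\ep_l^{-A}|H|$. Each $\tau\in\mathcal T_l$ inherits $h_\tau$, $s_\tau$ and properties (i), (ii) from the tree of $\mathcal S_l$ that contains it. Let $\mathcal T_0$ be the set of trees of the empty family, with $s_\tau=0$. Put
\[
\Lambda_l=\sum_{\tau\in\mathcal T_l}\sum_k\int_{O_k^\tau}(h_k-s_\tau)(Y_k-Y_{k_\tau-1})\,dX_k .
\]
Then $|\Lambda-\Lambda_0|=|\int Y_0\sum_kh_kdX_k|\le2|H|$. For $l\ge1$, property (ii) gives
\begin{equation}\label{unif}
\|h_{k(I)}-s_\tau\|_I\le3\ep_l\qquad(I\in\tau\in\mathcal T_l).
\end{equation}
Hence $|\Lambda_l|\lesssim\ep_lN\mm\to0$ as $l\to\infty$. Next, $\Lambda_l-\Lambda_{l+1}=\Lambda_l'+\Lambda_l''$, where
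\begin{align*}
\Lambda_l'&=\sum_{\tau'\subset\tau}\sum_k\int_{O_k^{\tau'}}(h_k-s_\tau)(Y_{k_{\tau'}-1}-Y_{k_\tau-1})\,dX_k,\\
\Lambda_l''&=\sum_{\tau'\subset\tau}\sum_k\int_{O_k^{\tau'}}(s_{\tau'}-s_\tau)\,Q_kg_{\tau'}\,d_kf_{\tau'},
\end{align*}
and the sums run over $\tau\in\mathcal T_l$ and $\tau'\in\mathcal T_{l+1}$.

\emph{The terms $\Lambda_l'$.} Let $n_\tau(x)$ count the trees $\tau'\subset\tau$ with $x\in I_{\tau'}$ and $k_{\tau'}>k_\tau$. Then $\sum_\tau\int n_\tau\lesssim\ep_{l+1}^{-A}|H|$. Fix a minimal cube $I$ of $\tau$. On $I$ the function $n_\tau$ is constant, and the integrand is
\[
\sum_{k_\tau\le k\le k(I)}(h_k-s_\tau)\,Q_{j(k)}g_\tau\;d_kf_\tau .
\]
Here $j(k)<k$ is nondecreasing, does not depend on $x\in I$, and changes $n_\tau$ times. The integrand vanishes if $n_\tau=0$.

For $l\ge1$, write $h_k-s_\tau=(h_\tau-s_\tau)+(h_k-h_\tau)$. The first part is estimated as in the proof of Lemma \ref{treeyoung}, using \eqref{steps}. The second part vanishes outside $F_I$. By the scalar form of \eqref{young} and by \eqref{steps}, it is bounded by $n_\tau^\gamma\one_{F_I}$ times the product of the $r$-variations of $P_\bullet f_\tau$ and $Q_\bullet g_\tau$ up to time $k(I)$. These variations are $P_{k(I)}$-measurable and $Q_{k(I)}$-measurable, respectively, so we can use $\|\one_{F_I}\|_I\le\ep_l$. Altogether,
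\[
|\Lambda_l'|\lesssim\ep_l\sum_\tau\int n_\tau^\gamma\,M_p\big(V^r(P_\bullet f_\tau)\big)\,M_p\big(V^r(Q_\bullet g_\tau)\big).
\]
Apply H\"older's inequality with the exponents $1/\gamma$, $q$, $q$, where $q=2/(1-\gamma)$. Since $\|f_\tau\|_q^q\lesssim\|f_\tau\|_2^2$, and likewise for $g_\tau$, \eqref{bessel} gives
\[
|\Lambda_l'|\lesssim\ep_l(\ep_{l+1}^{-A}\mm)^\gamma\mm^{1-\gamma}\lesssim\ep_l^{1/2}\mm .
\]
For $l=0$ we use \eqref{young} and \eqref{steps} pointwise. With $n_*=\sum_\tau n_\tau$,
\begin{align*}
|\Lambda_0'|\lesssim\int_Hn_*^\gamma\,V^r(X)V^r(Y)&\le\|n_*\|_1^\gamma\,|H|^{1-2\gamma}\,\|V^r(X)V^r(Y)\|_{1/\gamma}\\
&\lesssim\delta^{-(2A+1)\gamma}|H|\le\delta^{-\eta}|H|.
\end{align*}

\emph{The terms $\Lambda_l''$.} The function $s=s_{\tau'}-s_\tau$ has complexity $K=2\ep_{l+1}^{-A}$ on $\tau'$. It vanishes unless $I_{\tau'}\in\mathcal S_1\cup\dots\cup\mathcal S_{l+1}$. By \eqref{unif} and \eqref{norms}, $\|s\|_I\lesssim\kappa_l$ for $I\in\tau'$, where
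\[
\kappa_0=\delta^{-\eta}\sqrt{\lambda_1\lambda_2},\qquad\kappa_l=\ep_l\quad(l\ge1).
\]
Lemma \ref{struct} with $\theta=\ep_{l+1}^{3A}$, together with \eqref{bessel}, gives
\[
|\Lambda_l''|\lesssim\kappa_l\,\ep_{l+1}^{-12A\gamma}\|f\|_2\|g\|_2+\ep_{l+1}|H| .
\]
For $l\ge1$ this is $\lesssim\ep_l^{1/2}\mm$. For $l=0$ it is $\lesssim\delta^{-2\eta}|H|$, by \eqref{small}.

Finally, $\sum_{l\ge1}\ep_l^{1/2}\mm\lesssim\delta\mm=|H|$. This proves \eqref{goal}, and with it Proposition \ref{key} and Theorem \ref{main}. \qed

\section{Proof of Proposition \ref{counter}}

Give $\mathbb C^N$ its standard Gaussian measure. Let $(u_j)$ and $(v_l)$ be orthonormal bases, and let $\lambda>1$. Let $U_1^t$ multiply the coordinate $\langle z,u_j\rangle$ by $e^{it\lambda^{2j}}$, and let $U_2^t$ multiply $\langle z,v_l\rangle$ by $e^{-it\lambda^{2l+1}}$. For unit vectors $a$ and $b$, the functions
\[
f_1=\sum_ja_j\langle z,u_j\rangle,\qquad f_2=\sum_lb_l\overline{\langle z,v_l\rangle}
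\]
have $L^{p_i}$ norms independent of $N$. The kernel $K$ is a Riesz kernel, so for a constant $c_0\ne0$,
\[
\int\LL_\Omega f=c_0\sum_{j,l}\frac{\lambda^{2j}\,a_jb_l\langle v_l,u_j\rangle}{(\lambda^{4j}+\lambda^{4l+2})^{1/2}}\ \longrightarrow\ c_0\sum_{l<j}a_jb_l\langle v_l,u_j\rangle\qquad(\lambda\to\infty).
\]
The unitary matrix $(\langle v_l,u_j\rangle)$ is arbitrary, and the unit ball of matrices is the convex hull of the unitaries. Triangular truncation has norm comparable to $\log N$ \cite{KP}. So the last sum can be made $\gtrsim\log N$. Finally, $\LL_\Omega f$ is a quadratic polynomial in Gaussian variables, so its $L^p$ and $L^1$ norms are comparable, uniformly in $N$. \qed

\section*{Appendix: Proof of Lemma \ref{geom}}

Dilates of Christ cubes are Christ cubes with the same constants, so we may rescale.

For (ii), let $k\ge j$ and $I\in\DD_j$. The function $(1-P_k)\one_I$ is bounded by $1$ and lives within distance $O(2^{-k})$ of the boundary of $I$. These sets have measure $\lesssim2^{-c(k-j)}|I|$ and bounded overlap. The same holds for $Q_k$, and (ii) follows.

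For (i) and (iii), take $k=0$ and $j\ge0$. We use the following fact \cite{Chr1,RS}; see also \cite[Proposition 7.2]{CNSW}. Suppose that a polynomial map between Euclidean spaces has surjective differential at some point. Then the image under it of a density $\varphi\in C^1$, supported in a fixed ball, has a density $\varrho$ with
\[
\|\varrho(\cdot+z)-\varrho\|_1\lesssim|z|^c\|\varphi\|_{C^1}.
\]
For $\varphi\in C^1(\R^{2n})$ supported in a fixed large ball, put
\[
\mathcal A_\varphi u(x)=\int u(xe_1(v_1)e_2(v_2))\varphi(v)\,dv .
\]
Since $e_1$ and $e_2$ generate $G$, a sufficiently long alternating product of them has surjective differential somewhere. So for some integer $M$, the operator $(\mathcal A_\varphi^*\mathcal A_\varphi)^M$ is convolution with a compactly supported density that is H\"older continuous in $L^1$. By mollification, the same is true for group translations, with a smaller exponent. Hence
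\[
\|(1-E_j)(\mathcal A_\varphi^*\mathcal A_\varphi)^M\|_{2\to2}\lesssim2^{-cj}\|\varphi\|_{C^1}^{2M}.
\]
For a unit vector $u$ we have $\|\mathcal A_\varphi u\|_2^{2M}\le\langle(\mathcal A_\varphi^*\mathcal A_\varphi)^Mu,u\rangle$. Therefore
\begin{equation}\tag{A.1}
\|\mathcal A_\varphi(1-E_j)\|_{2\to2}\lesssim2^{-cj}\|\varphi\|_{C^1}.
\end{equation}
Also $\|\mathcal A_\varphi E_j\|_{1\to\infty}\lesssim2^{Cj}$. Interpolating for $\mathcal A_\varphi(E_{j+1}-E_j)$ and summing in $j$, we find that $\mathcal A_\varphi$ maps $L^{p_*}$ to $L^{p_*'}$ for some $p_*<2$. Fix a smooth $\chi\ge0$ equal to $1$ on a large ball. Then $P_0Q_0|v|\le\mathcal A_\chi|v|$, which gives (i).

For (iii), write
\[
P_0\one_OQ_0u(x)=\int a(x,v)\,u(xe_1(v_1)e_2(v_2))\,dv .
\]
Here $a(x,v)$ is the product of $\one_O(xe_1(v_1))$ and the indicator of a unit cube that contains $0$ and depends on $x$. Let $a_\ep$ be the mollification of $a$ in $v$ at scale $\ep$. By the small boundary property, $\int_{\mathcal B}\int|a-a_\ep|\,dv\,dx\lesssim\ep^c$ for every unit ball $\mathcal B\subset G$. With $t=2/p_*>1$, the operator with amplitude $a-a_\ep$ is bounded pointwise by
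\[
\|(a-a_\ep)(x,\cdot)\|_{t'}\,(\mathcal A_\chi|u|^t)^{1/t}(x).
\]
The second factor is locally controlled in $L^{tp_*'}$ by the $L^2$ norm of $u$, and $tp_*'>2$. H\"older's inequality on unit balls shows that this operator has norm $\lesssim\ep^c$ on $L^2$.

Expanding $a_\ep$ in a Fourier series in $v$, we write the remaining operator as $\sum_\mu a_\mu(x)\mathcal A_{\varphi_\mu}$ with $\sum_\mu\|a_\mu\|_\infty\|\varphi_\mu\|_{C^1}\lesssim\ep^{-C}$. By (A.1),
\[
\|P_0\one_OQ_0(1-E_j)\|_{2\to2}\lesssim\ep^c+\ep^{-C}2^{-cj}.
\]
Optimizing in $\ep$ proves (iii). \qed

\end{document}
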